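\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{[0,1]}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\intr}{\operatorname{int}}

\begin{document}

\title[Uniqueness of Embeddings of Affine Varieties]{An Oka Principle for Colliding Points and the Uniqueness of Embeddings of Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two closed algebraic embeddings of a smooth affine variety of dimension $k$ into $\C^n$ are known to differ by a holomorphic automorphism of $\C^n$ when $n\geq 2k+1$. We prove that $n\geq \frac32k+1$ suffices, and that this bound is optimal for every $k$. In particular, every polynomial embedding of $\C^2$ into $\C^4$ can be straightened holomorphically. The proof treats an embedded variety as a configuration of points which depend on a parameter and are allowed to collide. It rests on an Oka principle for the action of parametrized automorphisms on such configurations. We also extend algebraic embeddings of subvarieties to proper holomorphic embeddings in the Eliashberg--Gromov dimension.
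\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex affine variety of pure dimension $k\geq1$, not necessarily connected. By an \emph{embedding} we mean a proper injective holomorphic immersion. An embedding $X\to\C^n$ is \emph{algebraic} if its components belong to the ring $\C[X]$ of regular functions. We ask when $X$ sits in $\C^n$ in only one way, in the following sense.

\begin{definition}
Two embeddings $\varphi,\psi:X\to\C^n$ are \emph{equivalent} if $\psi=\alpha\circ\varphi$ for some holomorphic automorphism $\alpha$ of $\C^n$. An embedding $\C^k\to\C^n$ is \emph{straightenable} if it is equivalent to a linear one.
\end{definition}

With polynomial automorphisms and $X=\C^k$, this is the Embedding Problem of affine algebraic geometry \cite{Kr}. Nori, Srinivas \cite{Sr} and Kaliman \cite{K1} showed that any two algebraic embeddings differ by a polynomial automorphism if $n\geq2k+2$. Holomorphic automorphisms were then shown to save one dimension. Kaliman \cite{K2} straightened all polynomial embeddings of $\C$ into $\C^3$, and Feller and Stampfli \cite{FS} and Kaliman \cite{K3} proved equivalence for $n\geq2k+1$. These arguments use projections with at most finitely many double points. To our knowledge the problem has remained open for $n\leq 2k$, already for polynomial embeddings of $\C^2$ into $\C^4$. We determine the exact bound.

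\begin{theorem}\label{thm:main}
Let $X$ be a smooth affine variety of pure dimension $k$, and let $n\geq\frac32k+1$. Then any two algebraic embeddings of $X$ into $\C^n$ are equivalent. For every $k\geq1$ there is an $X$ for which this fails when $n=\lceil\frac32k\rceil$, the largest integer not covered.
\end{theorem}

\begin{corollary}\label{cor:straight}
Every polynomial embedding $\C^k\to\C^n$ with $n\geq\frac32k+1$ is straightenable.
\end{corollary}

The first new cases are $(k,n)=(2,4),(3,6),(4,7)$. Algebraicity cannot be dropped, since non-straightenable holomorphic embeddings exist whenever $1\leq k<n$; see \cite{FK}.

Theorem~\ref{thm:main} is a uniqueness counterpart to the theorem of Eliashberg--Gromov \cite{EG} and Sch\"urmann \cite{Sch}, by which a Stein manifold of dimension $k\geq2$ embeds into $\C^{\lfloor3k/2\rfloor+1}$. Forster \cite{Fo} showed that this dimension is optimal even for affine varieties. Our method also gives a relative form of that existence theorem.

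\begin{theorem}\label{thm:ext}
Let $X$ be a smooth affine variety of pure dimension $k$, and let $Y\subset X$ be a smooth closed subvariety of pure dimension $l$, where $1\leq l<k$. If $n\geq\lfloor\frac32k\rfloor+1$, then every algebraic embedding $Y\to\C^n$ extends to a holomorphic embedding $X\to\C^n$.
\end{theorem}

Such an extension was known for $n\geq2k+1$ \cite{ABT}, and in the optimal dimension for discrete $Y$ \cite{FIKP}. Neither of those results needs algebraicity.

The idea behind both theorems comes from the work of Kutzschebauch and Ramos-Peon \cite{KRP}. For a Stein manifold $W$ and $m\geq2$, let $\Aut_W(\C^m)$ be the group of holomorphic automorphisms of $W\times\C^m$ of the form $\alpha(w,z)=(w,\alpha^w(z))$, with the compact-open topology. They proved, for $\C^m$ and more generally for Stein manifolds with the density property, that only topology can prevent this group from moving $N$ distinct points, given as holomorphic functions of $w$, to constant positions. Now an algebraic subvariety of $\C^k\times\C^m$ which is finite over $\C^k$ is also a configuration of points of $\C^m$ depending on a parameter. However, its points are permuted by monodromy, and they collide over the branch locus. We show that the Oka principle survives this.

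Let $p:X\to W$ be a finite holomorphic map between complex manifolds of the same pure dimension. The direct image $E=p_*\hol_X$ is a vector bundle, whose fibre $E_w$ is the algebra of functions on the scheme-theoretic fibre of $p$. Let $Z\subset E^m$ be the open set of $m$-tuples which generate $E_w$ as a unital algebra. Holomorphic sections of $Z\to W$ are the same as holomorphic maps $g:X\to\C^m$ such that $(p,g)$ is an embedding.

\begin{theorem}\label{thm:oka}
Let $W$ be a connected Stein manifold, let $m\geq2$, and let $g_0,g^*$ be holomorphic sections of $Z$. There is an $\alpha$ in the path component of the identity of $\Aut_W(\C^m)$ with $\alpha\circ(p,g_0)=(p,g^*)$ if and only if $g_0$ and $g^*$ are homotopic through continuous sections of $Z$.
\end{theorem}

\begin{remark*}
When $p$ is a trivial covering, Theorem~\ref{thm:oka} is the theorem of \cite{KRP} for $\C^m$, and our proof follows the scheme of that paper. Jets at non-colliding points were treated by Ramos-Peon and Ugolini \cite{RPU}. The use of a space like $Z$, and the connectivity count in Proposition~\ref{prop:sections}, go back to \cite{EG,Sch}. Exchanging coordinates one at a time, as we do at the end, is the method of \cite{Sr,K1}.
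\end{remark*}

Throughout, \emph{general} means in a dense Zariski-open set, and a set of negative dimension is empty. We write $\overline B_R\subset\C^m$ and $\overline D_R\subset\C$ for the closed ball and the closed disc of radius $R$.

In Section~\ref{sec:AL} we let automorphisms act on $Z$, and we record the form of the Anders\'en--Lempert method that we need. In Section~\ref{sec:oka} we apply Gromov's Oka principle to $Z$ and show that the topological obstructions vanish in the stated range. Section~\ref{sec:proof} contains the proofs of the main theorems, except for the example showing optimality, which is given in Section~\ref{sec:last}.

\section{Finite Families and the Anders\'en--Lempert Lemma}\label{sec:AL}

Let $p:X\to W$ be as above, with $W$ connected and Stein. Such a map is flat, which is why $E$ is locally free. Let $d$ be its rank. We shall sometimes keep one more function fixed. So let $r\in\{0,1\}$, let $u:X\to\C^r$ be holomorphic, and for $s\geq1$ put
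\[
Z=Z(p,u,s)=\{g\in E_w^s:\ w\in W,\ \text{the components of $u$ and $g$ generate }E_w\}.
\]
The space of the introduction is the case $r=0$, $s=m$.

Elements which generate an algebra of dimension $d$ span it by their monomials of degree less than $d$. Hence $Z$ is open in $E^s$, and it is Zariski-open if the data are algebraic. Geometrically, $g\in E_w^s$ lies in $Z$ if and only if $(u,g)$ separates the points of $p^{-1}(w)$ and $d(u,g)$ is injective on $\ker dp_x$ at each of these points $x$. Thus the holomorphic sections of $Z$ are the maps $g:X\to\C^s$ for which $(p,u,g)$ is an embedding.

A holomorphic map $F:\C^r\times\C^s\to\C^s$ induces a fibre-preserving map $g\mapsto F(u,g)$ of $E^s$: one represents $g$ by holomorphic functions near $p^{-1}(w)$ and composes. Using representatives in a local frame of $E$, one sees that the induced map is holomorphic. In this way the automorphisms of $\C^r\times\C^s$ over $\C^r$ act on $Z$. A complete vector field $\Theta$ tangent to the fibres $\C^s$ induces the complete vertical field $g\mapsto\Theta(u,g)\in E^s_w$ on $Z$. When $r=0$ the group $\Aut_W(\C^s)$ acts in the same way, and we write $\alpha g$ for its action on sections.

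\begin{lemma}\label{lem:span}
Let $s\geq2$. There are complete holomorphic vector fields $\Theta_1,\dots,\Theta_M$ on $\C^r\times\C^s$, tangent to the fibres $\C^s$, such that the linear map
\[
\Lambda(g):\C^M\to E_w^s,\qquad \Lambda(g)\tau=\sum_j\tau_j\Theta_j(u,g),
\]
is surjective for every $w\in W$ and every $g\in Z_w$.
\end{lemma}

\begin{proof}
Every polynomial vector field on $\C^s$, $s\geq2$, is a finite sum of complete polynomial fields \cite{AL,FR}. Choose finitely many complete fields whose span contains all fields of degree less than $d$. If $r=1$, multiply them by the powers $y^i$, $0\leq i<d$, of the coordinate $y$ on $\C^r$. They remain complete. The span now contains $P\,\partial/\partial z_i$ for every $i$ and every polynomial $P$ on $\C^r\times\C^s$ of degree less than $d$. For $g\in Z_w$ the elements $P(u,g)$ fill $E_w$.
\end{proof}

We fix such fields and put
\[
\Phi_\tau=\exp(\tau_1\Theta_1)\circ\dots\circ\exp(\tau_M\Theta_M),\qquad \tau\in\C^M.
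\]
Then $\Lambda(g)$ is the derivative of $\tau\mapsto\Phi_\tau g$ at $\tau=0$. If $r=0$ and $\tau:W\to\C^M$ is holomorphic, we also write $\Phi_\tau$ for the corresponding element of $\Aut_W(\C^s)$.

Now let $r=0$, and let $f:W\times\C\to\C^M$ be holomorphic. For an integer $N\geq1$ define a continuous path $A^N_t\in\Aut_W(\C^s)$, $t\in\I$, by
\begin{equation}\label{eq:euler}
A^N_0=\id,\qquad A^N_t=\Phi_{(t-i/N)f(\cdot,\,i/N)}\circ A^N_{i/N}\quad\text{for }\ \frac iN\leq t\leq\frac{i+1}N .
\end{equation}

\begin{lemma}\label{lem:euler}
As $N\to\infty$, the maps $A_t^N$ converge to the flow of the time-dependent field $\sum_jf_j(w,t)\Theta_j$ on $W\times\C^s$. The convergence is uniform in $t\in\I$ and on every compact set of initial points whose trajectories exist for $0\leq t\leq1$. The same holds for the action of $A^N_t$ on $Z$ and the field $g\mapsto\Lambda(g)f(w,t)$.
\end{lemma}

\begin{proof}
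On either manifold, $\Phi_{hf}$ agrees with the time-$h$ flow of the field up to $O(h^2)$, uniformly on compact sets. So the assertion is the usual convergence of a consistent one-step scheme; see \cite[\S4.8]{F}.
\end{proof}

\section{The Oka Property}\label{sec:oka}

We use Gromov's Oka principle in the following form \cite{G}, \cite[Theorem 6.2.2]{F}.

\begin{theorem}[Gromov]\label{thm:gromov}
Let $\pi:\mathcal Z\to S$ be a holomorphic submersion onto a Stein manifold. Suppose that there is a holomorphic map $\sigma:\mathcal Z\times\C^M\to\mathcal Z$ with $\sigma(z,0)=z$ and $\pi(\sigma(z,\tau))=\pi(z)$, whose derivative in $\tau$ at $0$ maps onto $\ker d\pi_z$ for every $z$. Let $K\subset S$ be compact and $\hol(S)$-convex, and let $S'\subset S$ be a closed complex submanifold. Then a continuous section which is holomorphic near $K$, and whose restriction to $S'$ is holomorphic, is homotopic to a holomorphic section which agrees with it on $S'$ and is as close to it as desired on $K$.
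\end{theorem}

If $s\geq2$ and $Z\to W$ is onto, Lemma~\ref{lem:span} shows that the theorem applies to $Z\to W$ and to $Z\times\C\to W\times\C$, with $\sigma(g,\tau)=\Phi_\tau g$. It does not matter here that $Z\to W$ is in general not a fibre bundle.

For the rest of this section $X$ is a smooth affine variety of pure dimension $k$, $W=\C^k$, and $p,u$ are regular. Let $c(w)$ be the codimension of $E_w^s\setminus Z_w$ in $E_w^s$, with $c(w)=\infty$ if this set is empty.

\begin{lemma}\label{lem:top}
Suppose that $c(w)\geq2$ for all $w$.
\begin{enumerate}
\item[(a)] If $\dim\{w:c(w)\leq c\}\leq2c-1$ for every integer $c$ with $c\geq2$, then $Z$ has a continuous section.
\item[(b)] If $\dim\{w:c(w)\leq c\}\leq2c-2$ for every such $c$, then any two continuous sections of $Z$ are homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
By general position, $Z_w$ is $(2c(w)-2)$-connected. A morphism of complex algebraic varieties is a locally trivial topological fibration over a dense Zariski-open subset of its target \cite[Corollaire 5.1]{V}. By descending induction we obtain closed subvarieties
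\[
W=W_k\supset W_{k-1}\supset\dots\supset W_{-1}=\emptyset,\qquad \dim W_j\leq j,
\]
such that $S_j=W_j\setminus W_{j-1}$ is empty or smooth of pure dimension $j$, and $Z$ is locally trivial over $S_j$.

In case (a), every component of $S_j$ contains a point with $j\leq2c(w)-1$, because the points violating this inequality form a set of dimension less than $j$. So the fibres over $S_j$ are simply connected and $(j-1)$-connected. In case (b) they are $j$-connected, for the same reason. The groups $\pi_i(Z_w)$ are finitely generated and form a local system on $S_j$. Let $\mathcal F_i$ be its extension by zero to $W_j$. This is a constructible sheaf on an affine variety of dimension at most $j$, so the Artin--Grothendieck vanishing theorem \cite[Theorem 3.1.13]{L} gives
\begin{equation}\label{eq:artin}
H^q(W_j,\mathcal F_i)=0\qquad\text{for }q>j.
\end{equation}

(a) Suppose that a section is given over $W_{j-1}$. It extends to $W_j$ as a section of the vector bundle $E^s$. Since $Z$ is open, the extension lies in $Z$ over some closed regular neighbourhood $\mathcal N$ of $W_{j-1}$, taken in a triangulation of the pair. Over $W_j\setminus\intr\mathcal N\subset S_j$ we have a fibre bundle. The obstructions to extending the section from $\partial\mathcal N$ lie in the groups
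\[
H^{i+1}(W_j\setminus\intr\mathcal N,\partial\mathcal N;\mathcal F_i)\cong H^{i+1}(W_j,\mathcal F_i).
\]
These vanish for $i\leq j-1$ because $\mathcal F_i=0$, and for $i\geq j$ by \eqref{eq:artin}. Induction on $j$ gives a section over $W$.

(b) Argue in the same way on $W_j\times\I$, starting from the section given on $(W_{j-1}\times\I)\cup(W_j\times\{0,1\})$. The obstructions now lie in $H^i(W_j,\mathcal F_i)$. These groups vanish for $i\leq j$ because $\mathcal F_i=0$, and for $i>j$ by \eqref{eq:artin}.
\end{proof}

\begin{definition}
Put $\kappa=k-r$. The map $(p,u)$ is \emph{admissible} if $p$ is finite and the following hold.
\begin{enumerate}
\item[(A1)] The set of $w$ for which $u$ does not generate $E_w$ has dimension at most $\kappa$.
\item[(A2)] For every $\rho\geq1$, the set $\{x\in X:\dim\ker d(p,u)_x\geq\rho\}$ has dimension at most $\kappa-\rho^2$.
\end{enumerate}
When $r=0$, condition (A1) is vacuous and we say that $p$ is admissible.
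\end{definition}

\begin{proposition}\label{prop:sections}
Let $(p,u)$ be admissible and let $s\geq2$.
\begin{enumerate}
\item[(a)] If $\kappa\leq2s-1$, there is a holomorphic map $g:X\to\C^s$ such that $(p,u,g)$ is an embedding.
\item[(b)] If $\kappa\leq2s-2$, any two continuous sections of $Z$ are homotopic.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $E_w^s\setminus Z_w$ is a finite union of sets of two kinds. Two distinct points $x,x'\in p^{-1}(w)$ with $u(x)=u(x')$ contribute the subspace $\{g(x)=g(x')\}$, of codimension $s$. A point $x\in p^{-1}(w)$ with $\dim\ker d(p,u)_x=\rho\geq1$ contributes the set where $dg$ is not injective on this kernel, which has codimension $\max(s+1-\rho,0)$.

For $c\geq s$, condition (A1) gives $\dim\{c(w)\leq c\}\leq\kappa$. This is at most $2c-1$ in case (a), and at most $2c-2$ in case (b). For $0\leq c<s$, put $\rho=s+1-c\geq2$. In both cases (A2) gives
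\[
\dim\{c(w)\leq c\}\leq\kappa-\rho^2\leq2s-1-\rho^2=2c-2-(\rho-1)^2\leq2c-3.
\]
In particular $c(w)\geq2$ everywhere. Now apply Lemma~\ref{lem:top}, followed in case (a) by Theorem~\ref{thm:gromov}.
\end{proof}

Admissible maps are plentiful. Call a finite-dimensional subspace of $\C[X]$ an \emph{embedding space} if a basis of it defines an embedding of $X$.

\begin{lemma}\label{lem:general}
Let $V_1,\dots,V_{k+1}$ be embedding spaces, and let $(f_1,\dots,f_{k+1})\in\prod_iV_i$ be general. Put $p=(f_1,\dots,f_k)$ and $u=f_{k+1}$. Then $p$ and $(p,u)$ are admissible.

Suppose moreover that $k\leq2$, and that $V_{k+1}$ contains all polynomials of degree at most two in the components of some algebraic embedding. Then $(p,u)$ has only finitely many scheme-theoretic fibres of length at least three.
\end{lemma}

\begin{proof}
We repeatedly count dimensions in an incidence variety. If each point of a variety $T$ imposes a condition of codimension $e$ on the parameters, then for general parameters the condition holds on a subset of $T$ of dimension at most $\dim T-e$.

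Each $V_i$ embeds $X$ as a closed subvariety of an affine space. Let $\overline X$ be the closure of $X$ in the product of the projective completions of the first $k$ of these spaces. A point of $\overline X\setminus X$ lies at infinity in every factor. Indeed, the coordinates in any factor are polynomial functions, on $X$, of the coordinates in any other. For such a point, lying on the closure of the hyperplane $\{f_i=0\}$ is one linear condition on $f_i$. Since $\dim(\overline X\setminus X)\leq k-1$, for general parameters each such point lies off one of the $k$ hyperplanes, and $|f_i|$ then tends to infinity there. So $p$ is proper, and hence finite.

At each $x\in X$ the differentials of the elements of $V_i$ span the cotangent space. Having a kernel of dimension at least $\rho$ is therefore a condition of codimension $\rho^2$ for $dp_x$, and of codimension $\rho(\rho+1)\geq\rho^2+1$ for $d(p,u)_x$. This gives (A2) for both maps. For $x\neq x'$, the equation $(p,u)(x)=(p,u)(x')$ imposes $k+1$ conditions. It thus holds on a set of pairs of dimension at most $k-1$. Together with (A2) this gives (A1).

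For the last assertion fix an admissible $p$. As $k\leq2$, we have $\dim\ker dp\leq1$ everywhere, so each $E_w$ is a product of algebras $\C[t]/(t^e)$. Each fibre of $p$ therefore has only finitely many subschemes of length three. The space $V_{k+1}$ maps onto the algebra of functions on any of them, so being constant on one of them is a condition of codimension two on $u$. For general $u$, this occurs over a set of $w$ of dimension at most $k-2\leq0$. All the conditions are constructible, so the conclusion holds for general $(p,u)$.
\end{proof}

Lemma~\ref{lem:span} is not available for $s=1$. The next lemma replaces Proposition~\ref{prop:sections}(a) in the only cases where we need that value of $s$.

\begin{lemma}\label{lem:one}
Let $k\leq2$, and let $f=(p,u):X\to\C^{k+1}$ have all the properties in Lemma~\ref{lem:general}. Then there is a $g\in\hol(X)$ such that $(f,g)$ is an embedding.
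\end{lemma}

\begin{proof}
For $y\in\C^{k+1}$, let $A_y$ be the algebra of functions on the scheme-theoretic fibre of the finite map $f$. We need a function $g$ which generates every $A_y$. Let $\Gamma$ be the reduced subvariety where $\dim A_y\geq2$. By (A1), $\dim\Gamma\leq1$. Choose a finite set $F\subset\Gamma$ which meets every irreducible component of $\Gamma$ and contains its singular points and all points with $\dim A_y\geq3$.

The coherent sheaf $\mathcal M=(f_*\hol_X/\hol_{\C^{k+1}}\cdot1)\otimes\hol_\Gamma$ has fibre $A_y/\C\cdot1$ at $y$. It is a line bundle over $\Gamma\setminus F$. At a point of $\Gamma\setminus F$, a function generates $A_y$ exactly when its class in this fibre is nonzero.

Each $A_y$ is a product of algebras $\C[t]/(t^e)$, so it has a generator. Choose $g_0\in\C[X]$ which generates $A_y$ for all $y\in F$. Generating is a Zariski-open condition and $F$ meets every component, so the class of $g_0$ in $\mathcal M$ has only finitely many zeros on $\Gamma\setminus F$. Since $\Gamma$ is Stein and $H^2(\Gamma,\Z)=0$, there is a $\chi\in\hol(\Gamma)$ having exactly these zeros, with the same multiplicities.

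The quotient $g_0/\chi$ is a holomorphic section of $\mathcal M$. By Cartan's Theorem B it is the class of some $g\in\hol(X)$. This class does not vanish on $\Gamma\setminus F$. For $y\in F$, the image of $g$ in $A_y$ differs from $\chi(y)^{-1}g_0$ by a constant, and so it is again a generator.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We begin with Theorem~\ref{thm:oka}. Thus $W$ is again any connected Stein manifold, $r=0$ and $s=m\geq2$. Fix a Hermitian norm on $E^m$. For parametrized automorphisms, $|\alpha-\beta|$ denotes the distance between their $\C^m$-components.

We shall move $g_0$ closer and closer to $g^*$ over larger and larger compact sets. As in \cite{KRP}, the homotopy to $g^*$ has to be carried along, and it has to become small on those sets.

\begin{definition}
Let $L\subset W$ be compact. A holomorphic section $g$ of $Z$ is \emph{$L$-adapted} if it is joined to $g^*$ by a homotopy of continuous sections of $Z$ which equals $(1-t)g+tg^*$ over a neighbourhood of $L$.
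\end{definition}

\begin{lemma}\label{lem:glue}
Let $L'\subset\intr L''$ be compact sets. Let $a_t$ and $h_t$, $t\in\I$, be homotopies of sections of $Z$ such that $a_0=h_0$, $h_1=g^*$, and $a_1$ is holomorphic. Suppose that the segment from $a_t(w)$ to $h_t(w)$ lies in $Z$ for all $w\in L''$ and $t\in\I$. Then $a_1$ is $L'$-adapted.
\end{lemma}

\begin{proof}
Let $\chi:W\to\I$ be continuous, equal to $1$ near $L'$, and supported in $\intr L''$. Over the point $w$ we follow three paths in turn:
\begin{itemize}
\item the path $a_t(w)$, with $t$ decreasing from $1$ to $\chi(w)$;
\item the segment from $a_{\chi(w)}(w)$ to $h_{\chi(w)}(w)$;
\item the path $h_t(w)$, with $t$ increasing from $\chi(w)$ to $1$.
\end{itemize}
Parametrize them linearly, in times $(1-\chi)/3$, $(1+2\chi)/3$ and $(1-\chi)/3$. Where $\chi=0$ the segment is a constant path, and where $\chi=1$ only the segment remains. This is the required homotopy.
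\end{proof}

The next proposition is the inductive step. It is essential that $\delta$ does not depend on $L'$.

\begin{proposition}\label{prop:step}
Let $L\subset W$ be a compact $\hol(W)$-convex set, possibly empty, and let $R,\varepsilon>0$. There is a number $\delta=\delta(L,R,\varepsilon)>0$ with the following property. Let $g$ be an $L$-adapted section with $|g-g^*|<\delta$ on $L$, and let $L'\supset L$ be compact. Then there is a sequence of continuous paths $G^\nu_t\in\Aut_W(\C^m)$, $t\in\I$, with $G_0^\nu=\id$, such that:
\begin{enumerate}
\item[(a)] $|G_t^\nu-\id|<\varepsilon$ on $L\times\overline B_R$ for all $\nu$ and $t$;
\item[(b)] as $\nu\to\infty$, the maps $G_1^\nu$ and their inverses converge uniformly on compact subsets of $L'\times\C^m$, and $G_1^\nu g\to g^*$ uniformly on $L'$;
\item[(c)] every section $G_1^\nu g$ is $L'$-adapted.
\end{enumerate}
\end{proposition}

\begin{proof}
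Since $W$ is Stein, the surjective bundle map $\Lambda(g^*):W\times\C^M\to E^m$ has a holomorphic right inverse $T$. Let $C=1+8\max_L\|T\|$, with $C=1$ if $L$ is empty. Choose $\delta$ so small that the following two conditions hold.
\begin{enumerate}
\item[(i)] Over a neighbourhood $U_0$ of $L$, every $v\in E^m_w$ with $|v-g^*(w)|\leq4\delta$ lies in $Z$, and $\Lambda(v)T$ has an inverse of norm at most $2$.
\item[(ii)] For every continuous $f:\I\to\C^M$ with $|f|\leq C\delta$, the flow of $\sum_jf_j(t)\Theta_j$ exists on $\overline B_R$ up to time $1$ and moves its points by less than $\varepsilon/4$.
\end{enumerate}

\emph{Step 1: a small analytic homotopy.} Let $k_t$ be a homotopy showing that $g$ is $L$-adapted. Choose an open neighbourhood $U\subset U_0$ of $L$ over which $k_t=(1-t)g+tg^*$ and $|g-g^*|<\delta$. Let $\rho_0:\C\to\I$ and $\rho_1:\C\to\overline D_3$ be continuous retractions. Let $\chi:W\to\I$ be continuous, equal to $1$ near $L$, and supported in $U$. For $t\in\C$ put
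\[
\tilde k_t(w)=
\begin{cases}
(1-\theta)g(w)+\theta g^*(w),\quad \theta=\chi(w)\rho_1(t)+(1-\chi(w))\rho_0(t), & w\in U,\\
k_{\rho_0(t)}(w), & w\notin U.
\end{cases}
\]
Since $|1-\theta|\leq4$, this is a continuous section of $Z\times\C\to W\times\C$, by (i). It equals $g$ at $t=0$ and $g^*$ at $t=1$. It is holomorphic near $L\times\overline D_2$, and on that set it is within $3\delta$ of $g^*$. Theorem~\ref{thm:gromov} gives a holomorphic section $h$ over $W\times\C$ with
\[
h_0=g,\qquad h_1=g^*,\qquad |h_t-g^*|<4\delta\ \text{ on }L\times\overline D_2.
\]
By Cauchy's estimate, $\dot h_t=\partial h_t/\partial t$ satisfies $|\dot h_t|\leq4\delta$ on $L\times\I$.

\emph{Step 2: a vector field which follows the homotopy.} We solve the linear equation
\begin{equation}\label{eq:lift}
\Lambda(h_t(w))\,f(w,t)=\dot h_t(w)
\end{equation}
for a holomorphic map $f:W\times\C\to\C^M$. The bundle map $\Lambda(h)$ is surjective and $W\times\C$ is Stein, so a global solution exists. Near $L\times\I$ there is also the solution
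\[
f^0=T\,(\Lambda(h_t)T)^{-1}\dot h_t,
\]
which satisfies $|f^0|<C\delta$ on $L\times\I$. The difference of these two solutions is a section of the vector bundle $\ker\Lambda(h)$ near the holomorphically convex set $L\times\I$. Approximating it by a global section, we obtain a global solution $f$ of \eqref{eq:lift} with $|f|<C\delta$ on $L\times\I$.

Let $A^N_t$ be the paths \eqref{eq:euler} for this $f$. Equation \eqref{eq:lift} says that $t\mapsto h_t(w)$ is a trajectory of the induced field on $Z$. By Lemma~\ref{lem:euler} and (ii),
\begin{equation}\label{eq:AN}
\begin{gathered}
A^N_tg\to h_t\quad\text{uniformly on compact subsets of }W\times\I,\\
|A^N_t-\id|<\varepsilon/2\quad\text{on }L\times\overline B_R\text{ for large }N.
\end{gathered}
\end{equation}

\emph{Step 3: correction of the endpoint.} Choose a compact $\hol(W)$-convex set $L''$ with $L'\subset\intr L''$. Consider the fibre-preserving map $E^m\to Z$ given by $v\mapsto\Phi_{Tv}\,g^*(w)$ for $v\in E^m_w$. It sends the zero section to $g^*$, and its fibre derivative there is the identity. It is therefore biholomorphic near the zero section over $L''$. So for large $N$ there are holomorphic maps $\tau_N$ from a neighbourhood of $L''$ to $\C^M$ such that
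\[
\Phi_{\tau_N}g^*=A_1^Ng,\qquad \tau_N\to0\ \text{ uniformly on }L''.
\]
Fix a large $N$. By the Oka--Weil theorem there are holomorphic maps $\tau^\nu:W\to\C^M$ which converge to $\tau_N$ uniformly on $L''$. Put
\[
G^\nu_t=(\Phi_{t\tau^\nu})^{-1}\circ A^N_t .
\]
Then (b) holds, the limit of $G_1^\nu$ being $\Phi_{\tau_N}^{-1}\circ A^N_1$. Suppose that $N$ was taken large enough, and discard finitely many $\nu$. By \eqref{eq:AN} and the smallness of $\tau_N$, property (a) holds. For the same reasons, $G^\nu_tg$ is so close to $h_t$ over $L''$ that the segments between them lie in $Z$. Lemma~\ref{lem:glue} now gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oka}]
If $\alpha_t$ is a path from the identity to $\alpha$, then $\alpha_tg_0$ is a homotopy from $g_0$ to $g^*$. Conversely, assume that $g_0$ and $g^*$ are homotopic, that is, that $g_0$ is $\emptyset$-adapted. Exhaust $W$ by compact $\hol(W)$-convex sets $L_j$, with $L_0=\emptyset$ and $L_j\subset\intr L_{j+1}$.

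Say that a pair $(R,\varepsilon)$ is \emph{$j$-fine} for $\beta\in\Aut_W(\C^m)$ if every $G\in\Aut_W(\C^m)$ with $|G-\id|<\varepsilon$ on $L_j\times\overline B_R$ satisfies
\begin{equation}\label{eq:fine}
|G\beta-\beta|<2^{-j},\qquad |(G\beta)^{-1}-\beta^{-1}|<2^{-j}\qquad\text{on }L_j\times\overline B_j .
\end{equation}
Such pairs exist. Take $R\geq j+1$ with $\beta(L_j\times\overline B_j)\subset L_j\times\overline B_R$, and take $\varepsilon<2^{-j}$. This gives the first inequality. By Rouch\'e's theorem, $G^{-1}$ moves the points of $L_j\times\overline B_j$ by less than $\varepsilon$. For small $\varepsilon$, the second inequality then follows from the uniform continuity of $\beta^{-1}$ on $L_j\times\overline B_{j+1}$. The same argument shows that if a sequence $\beta^\nu$ and the sequence of its inverses converge uniformly on compact subsets of $L_j\times\C^m$, then a single pair is $j$-fine for all the $\beta^\nu$.

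We construct $\beta_j\in\Aut_W(\C^m)$, together with pairs $(R_j,\varepsilon_j)$ that are $j$-fine for $\beta_j$, such that $\beta_jg_0$ is $L_j$-adapted and
\begin{equation}\label{eq:ind}
|\beta_jg_0-g^*|<\min\bigl(2^{-j},\delta(L_j,R_j,\varepsilon_j)\bigr)\quad\text{on }L_j .
\end{equation}
For $j=0$ take $\beta_0=\id$ and any pair. Given $\beta_j$, apply Proposition~\ref{prop:step} to $g=\beta_jg_0$, with $L=L_j$, $L'=L_{j+1}$, $R=R_j$ and $\varepsilon=\varepsilon_j$. By (b), we can first choose a pair $(R_{j+1},\varepsilon_{j+1})$ which is $(j+1)$-fine for all the maps $G^\nu_1\beta_j$. We can then choose $\nu$ so large that $\beta_{j+1}=G^\nu_1\beta_j$ satisfies \eqref{eq:ind} at step $j+1$. By (c), $\beta_{j+1}g_0$ is $L_{j+1}$-adapted. This completes the induction.

By (a) and \eqref{eq:fine}, the sequences $\beta_j$ and $\beta_j^{-1}$ converge uniformly on compact subsets of $W\times\C^m$. Their limits are inverse to each other, so $\alpha=\lim\beta_j$ belongs to $\Aut_W(\C^m)$. By \eqref{eq:ind}, $\alpha g_0=g^*$. Finally, the path $G_t^\nu\beta_j$ from $\beta_j$ to $\beta_{j+1}$ stays within $2^{-j}$ of $\beta_j$ on $L_j\times\overline B_j$. These paths therefore concatenate to a path from the identity to $\alpha$.
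\end{proof}

We return to a smooth affine variety $X$ of pure dimension $k$, and write $n=k+m$. The inequality $n\geq\frac32k+1$ means that $k\leq2m-2$, and it forces $m\geq2$.

\begin{corollary}\label{cor:base}
Let $k\leq2m-2$, and let $p:X\to\C^k$ be admissible. Then any two holomorphic embeddings $X\to\C^n$ which have the components of $p$ among their components are equivalent.
\end{corollary}

\begin{proof}
After permuting coordinates, the embeddings are $(p,g_0)$ and $(p,g^*)$. The sections $g_0$ and $g^*$ are homotopic by Proposition~\ref{prop:sections}(b). Theorem~\ref{thm:oka} provides the required element of $\Aut_{\C^k}(\C^m)\subset\Aut(\C^n)$.
\end{proof}

It remains to change the projection $p$.

\begin{proposition}\label{prop:exchange}
Let $\varphi:X\to\C^n$ be an algebraic embedding, with $n\geq\frac32k+1$. Let $V\subset\C[X]$ be a finite-dimensional subspace containing all polynomials of degree at most two in the components of $\varphi$. For general $(b_1,\dots,b_k)\in V^k$, there are holomorphic embeddings $X\to\C^n$ whose first $k$ components are $b_1,\dots,b_k$, and all of them are equivalent to $\varphi$.
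\end{proposition}

\begin{proof}
Let $a_i=\ell_i\circ\varphi$, where $\ell_1,\dots,\ell_k$ are linearly independent linear forms on $\C^n$. Put
\[
p_j=(b_1,\dots,b_j,a_{j+1},\dots,a_k),\qquad 0\leq j\leq k.
\]
Both $V$ and the span of the components of $\varphi$ are embedding spaces. So for general $(\ell,b)$, Lemma~\ref{lem:general} shows that every $p_j$ is admissible, and that its conclusions hold for every pair $(p_{j-1},b_j)$, $1\leq j\leq k$. A general $b$ can be completed to such a choice of $(\ell,b)$.

Let $e_0$ be the composition of $\varphi$ with a linear automorphism whose first $k$ components are the $\ell_i$. For $1\leq j\leq k$ there is a holomorphic embedding
\[
e_j=(p_{j-1},b_j,g_j):X\to\C^k\times\C\times\C^{m-1}=\C^n .
\]
Indeed, if $m\geq3$ we apply Proposition~\ref{prop:sections}(a) with $r=1$ and $s=m-1$, noting that $\kappa=k-1\leq2s-1$. If $m=2$, then $k\leq2$ and we apply Lemma~\ref{lem:one}.

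The components of $e_j$ include those of $p_j$, and for $j\geq1$ also those of $p_{j-1}$. By Corollary~\ref{cor:base}, $e_{j-1}$ is equivalent to $e_j$ for each $j$. Hence $\varphi$ is equivalent to $e_k$, whose components include those of $p_k=(b_1,\dots,b_k)$. One more application of Corollary~\ref{cor:base} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given algebraic embeddings $\varphi$ and $\psi$, let $V$ be spanned by the polynomials of degree at most two in the components of both. A general $b\in V^k$ satisfies the conclusion of Proposition~\ref{prop:exchange} for $\varphi$ and for $\psi$. The two embeddings are therefore equivalent to a common third one. Optimality is shown in Example~\ref{ex:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $\varphi:Y\to\C^n$ be an algebraic embedding. Regular functions on $Y$ extend to $X$. So there is an embedding space $V\subset\C[X]$ whose restriction $V|_Y$ contains all polynomials of degree at most two in the components of $\varphi$. Take a general $p=(b_1,\dots,b_k)\in V^k$. It is admissible by Lemma~\ref{lem:general}. The number $m=n-k$ satisfies $m\geq2$ and $k\leq2m-1$. By Proposition~\ref{prop:sections}(a), with $r=0$, there is an embedding $e=(p,g):X\to\C^n$.

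The first $l$ components of $e|_Y$ form a general element of $(V|_Y)^l$, and $n\geq\frac32l+1$ because $l\leq k-1$. By Proposition~\ref{prop:exchange}, applied to $Y$, there is an $\alpha\in\Aut(\C^n)$ with $\alpha\circ e|_Y=\varphi$. Then $\alpha\circ e$ is the required extension.
\end{proof}

\section{Concluding Remarks}\label{sec:last}

Theorem~\ref{thm:main} can also be read as a statement about subvarieties.

\begin{corollary}
Let $X,X'\subset\C^n$ be smooth closed algebraic subvarieties of pure dimension $k$, with $n\geq\frac32k+1$. Every algebraic isomorphism $X\to X'$ extends to a holomorphic automorphism of $\C^n$. In particular, the biholomorphism type of $\C^n\setminus X$ depends only on $n$ and on the abstract variety $X$.
\end{corollary}

The bound on $n$ entered only through the topology of $Z$ and the choice of the intermediate embeddings; Theorem~\ref{thm:oka} holds in every codimension $m\geq2$. The following example shows that a topological obstruction does appear as soon as the bound is violated.

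\begin{example}\label{ex:sharp}
For every $k\geq1$ there is a smooth closed subvariety $X\subset\C^n$ of pure dimension $k$, with $n=\lceil\frac32k\rceil$, which has an algebraic involution that does not extend to a holomorphic automorphism of $\C^n$.
\end{example}

\begin{proof}
Put $m=\lceil k/2\rceil$ and $e=k-2m+1\in\{0,1\}$, so that $n=k+m=3m-1+e$. Use coordinates $(x,y,v,z)\in\C^m\times\C^m\times\C^e\times\C^{m-1}$, and let
\[
X_1=\{x_1y_1+\dots+x_my_m=1,\ z=0\},\qquad X_2=\{x=0\}.
\]
These varieties are smooth, disjoint, and of dimension $k$. Let $X=X_1\cup X_2$. Let $\iota$ be the involution of $X$ which exchanges $x_1$ and $y_1$ on $X_1$ and is the identity on $X_2$.

The sphere
\[
S=\{|x|=1,\ y=\bar x,\ v=0,\ z=0\}\subset X_1
\]
generates $H_{2m-1}(\C^n\setminus X_2;\Z)\cong\Z$. The involution preserves $S$ and acts on it by conjugating $x_1$, which reverses its orientation. An extension of $\iota$ would therefore act on this group by $-1$. But the group is also generated by a small sphere normal to $X_2$. A holomorphic automorphism which fixes $X_2$ pointwise acts complex linearly on the normal spaces, and so it preserves this generator. This is a contradiction.
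\end{proof}

The inclusion of $X$ and its composition with $\iota$ are thus inequivalent algebraic embeddings, which completes the proof of Theorem~\ref{thm:main}.

The variety in this example is disconnected, and the obstruction is a linking number. The example says nothing about $X=\C^k$, and we do not claim that Corollary~\ref{cor:straight} is optimal. Whether polynomial embeddings of $\C^k$ remain straightenable in all codimensions $m\geq2$ is not decided here. The first case left open is $\C^3\to\C^5$.

\end{document}
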